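# Highest weight modules at the critical level with arbitrary central character

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bezrukavnikov and Lin described the Iwahori-monodromic modules at the critical level whose central character is a nilpotent oper. We describe this abelian category for every central character. It depends only on the monodromy of the oper, and it is governed by the noncommutative Springer resolution of the centralizer of the semisimple part of the monodromy. We deduce the Feigin–Frenkel multiplicity formula for restricted Verma modules of arbitrary regular weight.

## 1. Introduction

Let $\mathfrak g$ be a complex semisimple Lie algebra with Cartan subalgebra $\mathfrak t$, roots $\Phi$ and Weyl group $W_{\mathfrak g}$. Let $\hat{\mathfrak g}$ be its affinization, always taken at the critical level. Let $\check G$ be the adjoint group of the dual Lie algebra $\check{\mathfrak g}$. (In [BL] the roles of $\mathfrak g$ and $\check{\mathfrak g}$ are exchanged.)

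Central characters of $\hat{\mathfrak g}$ are $\check G$-opers $\chi$ on the punctured disc. Let $\mathsf O_\chi$ be the category of smooth $\hat{\mathfrak g}$-modules with central character $\chi$ that are integrable for the pro-unipotent radical of the Iwahori subgroup.

For a reductive Lie algebra $\mathfrak h$, let $A^{\mathfrak h}$ be the noncommutative Grothendieck–Springer resolution of [BM]. It is a finite projective $\mathbb C[\mathfrak h]$-algebra. Write $A^{\mathfrak h}_e$ for its fibre at $e\in\mathfrak h$.

### Previous results

* Bezrukavnikov and Lin [BL], building on the derived equivalence of Frenkel and Gaitsgory [FG2], treated *nilpotent* opers $\chi$ with residue $e$. They identified the finite length objects of $\mathsf O_\chi$ with finite-dimensional $A^{\check{\mathfrak g}}_e$-modules. This covers only the highest weights $w\rho-\rho$.
* For regular opers, which are among the nilpotent ones, there are localization theorems of Frenkel–Gaitsgory [FG3] and Raskin–Yang [RY].
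* Nam [N] describes the DG category of Iwahori-equivariant modules by ind-coherent sheaves. This covers integral weights, at the derived level.
* Feigin and Frenkel conjectured that the multiplicities of restricted Verma modules are values of periodic Kazhdan–Lusztig polynomials [AF, Conjecture 1.1]. Arakawa and Fiebig [AF] proved this for antidominant simple modules and for subgeneric blocks. Fiebig [Fi] described the subgeneric restricted blocks.

I recall that G. Dhillon and D. Yang have announced work on the Feigin–Frenkel conjecture in lectures. I know of no written account of it.

### New results

**Theorem A.** *Let $\chi$ be any oper on the punctured disc. If $\chi$ does not have a regular singularity, then $\mathsf O_\chi=0$. Otherwise let $s\exp(2\pi i e)$ be the Jordan decomposition of its monodromy, and let $\mathfrak h\ni e$ be the centralizer of $s$ in $\check{\mathfrak g}$. There is an equivalence of abelian categories*
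$$\mathsf O_\chi\;\simeq\;\bigl(A^{\mathfrak h}_e\text{-Mod}\bigr)^{\oplus [W_{\mathfrak g}:W_{\mathfrak h}]}.$$
*Modules of finite length correspond to finite-dimensional modules.*

There is no integrality or regularity assumption. In particular, $\mathsf O_\chi$ depends up to equivalence only on the local system underlying $\chi$, as predicted in [FG1]. We prove a stronger statement, graded and in families (Theorem 7.1). The equivalence depends on choices, and we do not compare it with the functor of [BL].

Write $M(\mu)$, $\bar M(\mu)$ and $L(\mu)$ for the Verma, restricted Verma and simple modules of highest weight $\mu-\rho$, where $\mu\in\mathfrak t^*\oplus\mathbb Z\delta$. For $\lambda\in\mathfrak t^*$ put
$$\Phi_\lambda=\{\alpha\in\Phi:\langle\lambda,\check\alpha\rangle\in\mathbb Z\},\qquad W=\{w\in W_{\mathfrak g}:w\lambda-\lambda\in\mathbb Z\Phi\}.$$
Then $W$ is the Weyl group of $\Phi_\lambda$. Let $w_0$ be its longest element. We always take $\lambda$ *dominant*, meaning $\langle\lambda,\check\alpha\rangle\ge0$ for $\alpha\in\Phi_\lambda^+$.

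Let $\mathfrak h\subset\check{\mathfrak g}$ be the centralizer of $\exp(2\pi i\lambda)$, with its grading $\mathfrak h=\bigoplus\mathfrak h_k$ by $\operatorname{ad}\lambda$. Let $e_0$ be the sum of the simple root vectors of $\mathfrak h_0$.

The hyperplanes $\langle\alpha,\cdot\rangle\in\mathbb Z$, for $\alpha\in\Phi_\lambda$, cut $\mathbb R\check\Phi_\lambda$ into alcoves. Let $C_0$ be the fundamental one. Every alcove is uniquely of the form $C=w^{-1}C_0+\nu$ with $w\in W$ and $\nu\in\mathbb Z\check\Phi_\lambda$. Put
$$\operatorname{wt}(C)=w\lambda+\langle\lambda,\nu\rangle\delta .$$
Let $d_{C,C'}=[\hat Z(C):\hat L(C')]$ be the decomposition numbers of baby Verma modules in the principal block of $G_1T$-modules, for the root system $\check\Phi_\lambda$ in characteristic $p\gg0$. By [AJS], they are the values at $1$ of Lusztig's periodic polynomials [Lu].

**Theorem B.** *(a) For every dominant $\lambda$ and $w\in W$, the module $\bar M(w\lambda)$ has finite length. Its composition multiplicities are those of the graded $A^{\mathfrak h}_{e_0}$-module $\Delta'_w\otimes_R\mathbb C$ of Section 6.*

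*(b) If $\lambda$ is regular, then for all $\mu\in W\lambda+\mathbb Z\delta$ and all alcoves $C'$,*
$$[\bar M(\mu):L(\operatorname{wt}C')]=\sum_{C:\ \operatorname{wt}C=\mu}d_{C,C'} .$$

For $\lambda$ outside finitely many hyperplanes the sum has at most one nonzero term, and (b) is the formula conjectured by Feigin and Frenkel.

### Method

We do not use [BL] or localization on the affine flag variety. We kill only half of the centre, as for the "positively restricted" modules of [Fi], and we deform the highest weight. Both sides then have a Soergel functor to modules over the same commutative ring, and it suffices to compare them in codimension one. This strategy comes from [So], [AJS] and [Ro]. Losev [Lo] and Situ [Si] proved related results for quantum groups. The step specific to the critical level is Lemma 5.5, which identifies an extension class of Verma modules with a monodromy coefficient.

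## 2. Quoted results on $\hat{\mathfrak g}$

We assume that $\mathfrak g$ is simple of rank $r$. The semisimple case follows by taking tensor products (see the end of Section 7).

Let $\hat{\mathfrak n}=\mathfrak n+t\mathfrak g[t]$, and let $\hat{\mathfrak n}_-$ be the opposite subalgebra. Integrability means that each vector is killed by all weight spaces of $U(\hat{\mathfrak n})$ of large height. We give $\mathfrak g t^{-d}$ degree $d$. The shift $\langle k\rangle$ raises degrees by $k$, so $M(\mu)\langle k\rangle=M(\mu-k\delta)$.

Let $E_\alpha\in\check{\mathfrak g}$ be a root vector of weight $\check\alpha$. Let $p_{-1},2\rho,p_1$ be a principal $\mathfrak{sl}_2$-triple in $\check{\mathfrak g}$, and put $\mathfrak v=\ker\operatorname{ad}p_1$.

**(F1) The centre** (Feigin–Frenkel; [F, Chapters 4, 8, 9]). The centre is topologically generated by the modes $z_{i,d}$, of degree $d\in\mathbb Z$, of $r$ central fields. Opers with regular singularity are cut out by the $z_{i,d}$ with $d<0$, and have coordinate ring $\mathbb C[z_{i,d}:d\ge0]$. They are the $\check N[[t]]$-gauge classes of operators in $t\partial_t+p_{-1}+\check{\mathfrak b}[[t]]$. Each class has a unique representative
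$$t\partial_t+p_{-1}+\sum_{k\ge0}v_kt^k,\qquad v_k\in\mathfrak v,$$
and the coordinates of $v_k$ have degree $k$.

On vectors killed by $t\mathfrak g[t]$, the $z_{i,0}$ act as generators of the centre $Z(\mathfrak g)$ of $U(\mathfrak g)$. Let $\sigma_i(\mu)$ be their values on $M(\mu)$. The equations $z_{i,0}=\sigma_i(\mu)$ say that $p_{-1}+v_0$ has the same invariants as $-\mu$.

We choose the central fields to be quasi-primary eigenvectors of the Chevalley involution. By the formula for contragredient modules [FHL, §5.2], the usual duality of category $\mathcal O$ then transposes $z_{i,d}$ to $\pm z_{i,-d}$.

**(F2) Freeness** ([F, §9.5], [AF]). The module $M(\mu)$ is free over $\mathbb C[z_{i,d}:d>0]$. Its quotient by these generators is $\bar M(\mu)$.

**(F3) Wakimoto modules** ([F, Chapter 6 and Theorem 8.3.3]). Let $\Pi_\mu$ be the ring of functions on the space of operators
$$t\partial_t+p_{-1}-\mu+\sum_{k>0}b_kt^k,\qquad b_k\in\mathfrak t^*. \tag{2.1}$$
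Taking the gauge class defines the Miura homomorphism $\mathrm{Mi}_\mu$ from the centre to $\Pi_\mu$. There is a $\hat{\mathfrak g}$-module $M_{\mathfrak g}\otimes\Pi_\mu$ on which the centre acts through $\mathrm{Mi}_\mu$. The Fock space $M_{\mathfrak g}$ is nonnegatively graded, and $\mathfrak n[t,t^{-1}]$ acts on this factor only. The vector $|0\rangle\otimes1$ is a highest weight vector of weight $\mu-\rho$ and degree $0$.

**(F4) Multiplicities** ([AF, Theorem 1.2]). Let $\mu\in\mathfrak t^*$.

1. If $\mu$ is antidominant, then $[\bar M(\mu'):L(\mu)]$ is $1$ for $\mu'$ in the orbit of $\mu$ under its finite integral Weyl group, and $0$ otherwise.
2. Suppose that $\beta$ is the only positive integral root of $\mu$ and that $n=\langle\mu,\check\beta\rangle>0$. Then $[\bar M(\mu'):L(\mu)]$ is $1$ for $\mu'\in\{\mu,\ s_\beta\mu+n\delta\}$, and $0$ otherwise.

**(F5) Soergel's Endomorphismensatz** [So]. If $P_{\rm fin}$ is the projective cover of a simple Verma module in the BGG category of $\mathfrak g$, then $Z(\mathfrak g)\to\operatorname{End}P_{\rm fin}$ is onto.

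By the Lefschetz principle, (F2)–(F4) hold over every extension field of $\mathbb C$.

## 3. Opers

Fix a dominant $\lambda$, and let $\mathfrak b\subset\mathfrak h$ be the Borel subalgebra given by $\Phi_\lambda^+$. Let $(S,\mathfrak m)$ be the completed local ring of $\mathfrak t^*$ at $0$, with tautological point $\tau\in\mathfrak t^*\otimes S$. Put
$$\mu_w=w(\lambda+\tau),\qquad R=S[z_{i,d}:d>0],\qquad \tilde R=\mathbb C[\mathfrak t^*]\otimes_{\mathbb C[\mathfrak t^*]^W}R .$$
Setting $z_{i,0}=\sigma_i(\lambda+\tau)$ gives a universal oper over $R$. Let $\xi$ be the tautological point of the first factor of $\tilde R$, and put $R_w=\tilde R/(\xi-w\tau)$ for $w\in W$. Both $\xi$ and $\tau$ have degree $0$.

For a connection over a field, let $h^0$ be the dimension of the space of horizontal sections in $\check{\mathfrak g}((t))$.

**Lemma 3.1.** *The universal oper is $\check G(R[[t]])$-gauge equivalent to*
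$$t\partial_t-\lambda-\sum_{k\ge0}x_kt^k,$$
*where $x_0=\tau+e_0$ and $x_k\in\mathfrak h_k\otimes R$ has coefficients of degree $k$. The element $x=\sum x_k\in\mathfrak b\otimes R$ has these properties.*

1. *At every field-valued point of $R$, the number $h^0$ is the dimension of the centralizer of $x$ in $\mathfrak h$.*
2. *At every $\mathbb C$-point, $x$ is nilpotent and the monodromy is $\exp(2\pi i\lambda)\exp(2\pi ix)$.*
3. *At some $\mathbb C$-point, $x$ is regular in $\mathfrak h$.*

*Proof.* The elements $p_{-1}+v_0$ and $-(\lambda+x_0)$ of $\check{\mathfrak g}\otimes S$ are regular and have the same invariants. By Kostant's theorem and Hensel's lemma they are conjugate under $\check G(S)$.

Gauging by $\exp(yt^k)$ changes the coefficient of $t^k$ by $-(k-\operatorname{ad}(\lambda+x_0))y$ and fixes the lower coefficients. This operator is invertible on every eigenspace of $\operatorname{ad}\lambda$ other than $\mathfrak h_k$. Induction on $k$ gives the normal form, and each step preserves homogeneity.

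The operator $t\partial_t-\operatorname{ad}\lambda$ commutes with $\operatorname{ad}\sum x_kt^k$. On its eigenspace with eigenvalue $c\in\mathbb C$, the connection acts as $c-\operatorname{ad}x$. The eigenvalues of $\operatorname{ad}x$ lie in $\mathfrak m$, so this is invertible for $c\neq0$. The eigenspace for $c=0$ is a copy of $\mathfrak h$. This proves (1). Part (2) holds because $t^\lambda t^x$ is a fundamental solution.

For (3), let $y=\sum y_k$ be the sum of the simple root vectors of $\mathfrak h$, so that $y_0=e_0$. The constant term of $t\partial_t-\lambda-\sum y_kt^k$ is regular, hence conjugate to some $p_{-1}+v_0$. From $\check{\mathfrak g}=\mathfrak v\oplus[p_{-1},\check{\mathfrak g}]$, descending induction on the principal grading gives
$$\check{\mathfrak g}=\mathfrak v+\bigl(k+\operatorname{ad}(p_{-1}+v_0)\bigr)\check{\mathfrak g}.$$
So this connection is gauge equivalent to an oper given by a $\mathbb C$-point of $R$. It has $h^0=r$, and (1) applies. ∎

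Thus $x$ defines a graded homomorphism $\mathbb C[\mathfrak b]\to R$, where linear functions on $\mathfrak h_k$ have degree $k$.

For a prime $\mathfrak p\subset S$, write $\Lambda$ for the completion of $S_{\mathfrak p}$ and $K$ for its residue field. Subscripts $\Lambda$ and $K$ denote base change from $S$. Call $\mathfrak p$ *resonant* if $\mathfrak p=(a)$, where
$$a=\langle\tau,\check\alpha\rangle,\qquad \alpha\in\Phi_\lambda^+,\qquad n=\langle\lambda,\check\alpha\rangle>0 .$$
We keep the notation $a,\alpha,n$ whenever $\mathfrak p$ is resonant.

A root $\gamma$ is integral for $\lambda+\tau$ over $K$ exactly when $\gamma\in\Phi_\lambda$ and $\langle\tau,\check\gamma\rangle\in\mathfrak p$. If $\mathfrak p$ has height at most one, there is at most one such positive root.

**Lemma 3.2.** *Let $\mathfrak p$ have height at most one.*

1. *If $\mathfrak p$ is not resonant, then $x$ is regular at every point of $R_\Lambda$.*
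2. *If $\mathfrak p$ is resonant, then $x$ is conjugate over $R_\Lambda$, compatibly with the gradings, to $\tau+fE_\alpha$ with $f$ of degree $n$. If $w\in W$ and $w\alpha>0$, then the image $\bar f\in R_K$ is a basis of the degree $n$ part of $\ker(\mathrm{Mi}_{\mu_w}:R_K\to\Pi_{\mu_w})$.*

*Proof.* (1) The element $\tau+e_0$ is everywhere regular in $\mathfrak h_0$, and over $\Lambda$ it acts invertibly on $\mathfrak h/\mathfrak h_0$. So it is regular in $\mathfrak h$. Conjugation by the cocharacter $\lambda$ contracts $x$ to it, so $x$ is regular too.

(2) For $\gamma\in\Phi_\lambda^+\setminus\{\alpha\}$, the element $\langle\tau,\check\gamma\rangle$ is a unit of $\Lambda$. We can therefore remove the $E_\gamma$-components of $x$, in order of height, by homogeneous unipotent conjugations. This gives $f$. By Lemma 3.1(3), $x$ is regular at the generic point of $R/\mathfrak pR$, so $\bar f\ne0$.

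Put $\mu=\mu_w\in\mathfrak t^*_K$. Its only positive integral root is $w\alpha$, with value $n$. The operators (2.1) take values in $\check{\mathfrak b}_-$. On $\check{\mathfrak b}_-$ the operator $k+\operatorname{ad}(p_{-1}-\mu)$ has eigenvalues $k$ and $k+\langle\mu,\check\gamma\rangle$ with $\gamma>0$, so it is invertible for $k>0$. Hence (2.1) is gauge equivalent to $t\partial_t+p_{-1}-\mu$, and then to $t\partial_t-\mu$. Thus $h^0=r+2$, and Lemma 3.1(1) gives $\mathrm{Mi}_\mu(\bar f)=0$.

In degree $k$, the differential of the Miura map at the origin is the map of $r$-dimensional spaces
$$\mathfrak t^*\to\check{\mathfrak b}\big/\bigl(k+\operatorname{ad}(p_{-1}-\mu)\bigr)\check{\mathfrak n}.$$
An element of its kernel comes from an element of $\check{\mathfrak n}\cong\check{\mathfrak g}/\check{\mathfrak b}_-$ killed by the induced operator. That operator has eigenvalues $k-\langle\mu,\check\gamma\rangle$ with $\gamma>0$. So the differential is bijective for $k\neq n$, and has kernel of dimension at most one for $k=n$.

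It follows that $\mathrm{Mi}_\mu$ is injective on the subalgebra generated in degrees less than $n$, and that its kernel in degree $n$ has dimension at most one. ∎

For resonant $\mathfrak p$ and $w\alpha>0$, define a graded $\tilde R_\Lambda$-module $I_w=R_\Lambda u\oplus R_\Lambda v$, with $\deg u=0$ and $\deg v=-n$, by
$$\xi=ws_\alpha\tau+Y\cdot w\alpha,\qquad Yu=au+fv,\qquad Yv=0. \tag{3.1}$$
It is an extension of $(R_w)_\Lambda$ by $(R_{ws_\alpha})_\Lambda\langle-n\rangle$. Its isomorphism class depends only on the line $K\bar f$, since we may rescale $v$ and replace $u$ by $u+gv$.

## 4. A comparison principle

Let $\mathcal M$ be a Grothendieck category of graded $R$-modules with additional $R$-linear operators. We assume that kernels, colimits and shifts are computed on the underlying modules. Write $\operatorname{HOM}$ and $\operatorname{END}$ for the sums of homomorphisms of all degrees. Let $\mathcal M_\Lambda$ be the category of objects with a compatible action of $\Lambda$.

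Suppose that $P_0\in\mathcal M$ is a finitely presented projective object with $\operatorname{END}P_0=\tilde R$. The functor $\Psi=\operatorname{HOM}(P_0,-)$ to graded $\tilde R$-modules is exact and preserves colimits. It has a right adjoint $\mathsf G$, and $\Psi\mathsf G=\mathrm{id}$.

Call $N$ *good* if it is flat over $S$ and, for every prime $\mathfrak q\subset S$, the functor $\Psi$ kills no nonzero subobject of $N/\mathfrak qN$. Extensions of good objects are good.

A *model* is such a pair $(\mathcal M,P_0)$, together with objects $\Delta_w$ for $w\in W$, satisfying the following.

* **(M1)** $\mathcal M$ is generated by finitely presented objects $Q$ with $\Psi Q$ finitely presented.
* **(M2)** Each $\Delta_w$ is good, and $\Psi\Delta_w\cong R_w$.
* **(M3)** Let $\mathfrak p$ have height at most one. If $\mathfrak p$ is not resonant, the shifts of $(P_0)_\Lambda$ generate $\mathcal M_\Lambda$. If it is resonant, $\mathcal M_\Lambda$ is generated by the shifts of $(P_0)_\Lambda$ and of projective objects $P_w$, for $w\alpha>0$, with $\Psi P_w\cong I_w$.

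Shifts of the $\Delta_w$ are called *standard*. Let $\mathcal M^\Delta$ be the category of objects with a finite filtration by standard objects.

**Proposition 4.1.** *In a model, the unit $N\to\mathsf G\Psi N$ is an isomorphism for good $N$. For two models $\mathcal M$ and $\mathcal M'$, the functors $\mathsf G'\Psi$ and $\mathsf G\Psi'$ are inverse graded $R$-linear equivalences between $\mathcal M^\Delta$ and $\mathcal M'^\Delta$. They match $\Delta_w$ with $\Delta_w'$ and preserve short exact sequences.*

*Proof.* Let $\eta_X:X\to\mathsf G\Psi X$ be the unit. Its kernel and cokernel are killed by $\Psi$. Let $N$ be good. For a finite $S$-module $F$, the object $N\otimes_SF$ is filtered by objects $N/\mathfrak qN$, so $\eta_{N\otimes F}$ is injective.

We use the following observation.

$(*)$ *If $c\in S$ acts injectively on $X$, and $\eta_X$ and $\eta_{X/cX}$ are injective, then $c$ acts injectively on $\operatorname{coker}\eta_X$.*

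Indeed, let $y\in\mathsf G\Psi X$ with $cy\in X$. Then $cy$ maps to zero in $\mathsf G\Psi(X/cX)$, so $cy\in cX$. Since $c$ is injective on $\mathsf G\Psi X$, we get $y\in X$.

By $(*)$, $\operatorname{coker}\eta_N$ is torsion-free over $S$. By (M3) for $\mathfrak p=0$, every object killed by $\Psi$ is torsion. So $\eta_N$ is an isomorphism.

It follows that for $0\ne b\in S$, the kernel of $b$ on $R^1\mathsf G(\Psi N)$ is $\operatorname{coker}\eta_{N/bN}$. Applying $(*)$ to $N/bN$ gives:

$(**)$ *No nonzero element of $R^1\mathsf G(\Psi N)$ is killed by two coprime elements of $S$.*

Now let $M$ and $N$ be good, and consider an exact sequence of graded $\tilde R$-modules
$$0\to\Psi N\to X\to\Psi M\to0 .$$
Applying $\mathsf G$ gives an exact sequence $0\to N\to\mathsf GX\to M\to J\to0$, with $J\subset R^1\mathsf G(\Psi N)$ and $\Psi J=0$. By $(**)$, $J$ vanishes if and only if $J_\Lambda=0$ for all $\mathfrak p$ of height at most one.

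By (M1), $\mathsf G$ commutes with filtered colimits, hence with the flat base change $S\to\Lambda$. By (M3) and adjunction, $J=0$ is therefore equivalent to the following condition:
$$\operatorname{HOM}(I_w,X_\Lambda)\to\operatorname{HOM}(I_w,(\Psi M)_\Lambda)\ \text{ is onto, for all resonant }\mathfrak p\text{ and all }w\text{ with }w\alpha>0. \tag{4.1}$$
This condition does not mention the model.

Put $\mathsf F=\mathsf G'\Psi$. Then $\mathsf F\Delta_w\cong\Delta_w'$. Let $0\to N\to E\to M\to0$ be exact in $\mathcal M^\Delta$, and suppose that $\mathsf FN$ and $\mathsf FM$ are good. The image of the sequence under $\Psi$ satisfies (4.1), because $\mathsf G\Psi E=E$. Hence its image under $\mathsf F$ is exact.

By induction on the length of a filtration, $\mathsf F$ maps $\mathcal M^\Delta$ to $\mathcal M'^\Delta$ and is exact. The same holds for $\mathsf G\Psi'$. The two functors are inverse because $\Psi'\mathsf G'=\mathrm{id}$, $\Psi\mathsf G=\mathrm{id}$, and the units are isomorphisms on good objects. ∎

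## 5. The Kac–Moody model

Let $D=S[[\xi]]$ be the completed local ring of $\mathfrak t^*\times\mathfrak t^*$ at the origin. Let $\mathsf O_R$ be the category of integrable $\hat{\mathfrak g}$-modules $M=\bigoplus M_\gamma$, in the sense of Section 2, graded by $\gamma=\bar\gamma-d\delta\in\mathbb Z\Phi\oplus\mathbb Z\delta$ and equipped with a commuting action of $D$, such that:

1. $\mathfrak t$ acts on $M_\gamma$ by $\lambda+\bar\gamma+\xi-\rho$;
2. $z_{i,d}=0$ for $d<0$, and $z_{i,0}=\sigma_i(\lambda+\tau)$.

Objects of $\mathsf O_R$ are graded $R$-modules, with $M_{\bar\gamma-d\delta}$ in degree $d$.

Let $\Delta_w$ be the Verma module over $S$ of highest weight $\mu_w-\rho$, with generator in weight $\gamma=w\lambda-\lambda$ and with $\xi=w\tau$. Let $\hat M_\nu$ be the Verma module over $D$ generated in weight $\nu$ and satisfying only condition 1. By (F2), Nakayama's lemma and a comparison of ranks, $\hat M_\nu$ is free over $D[z_{i,d}:d>0]$. Likewise $\Delta_w$ is free over $R$.

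Put
$$D_\nu=D\big/\bigl(\sigma_i(\lambda+\bar\nu+\xi)-\sigma_i(\lambda+\tau)\bigr)_{i},\qquad \tilde\Delta_\nu=\hat M_\nu\otimes_DD_\nu .$$
The ring $D_\nu$ is zero unless $\lambda+\bar\nu\in W\lambda$. In that case its equations form a regular sequence, and $D_\nu\cong S\otimes_{S^{W_0}}S$, where $W_0$ is the stabilizer of $\lambda$. It has the usual filtration by the graphs $\xi=w\tau$, one for each $w$ with $w\lambda=\lambda+\bar\nu$. By $W_0$-symmetry, any one of these graphs can be taken as the top quotient. So $\tilde\Delta_\nu$ is filtered by the corresponding shifts of the $\Delta_w$, with any prescribed one on top.

Let $\mathsf O_R^{\le m}$ consist of the objects all of whose weights have height at most $m$. Filter such an object by the submodules generated by the weights of height at least $j$. We call the subquotients its *layers*.

**Lemma 5.1.** *The functor $M\mapsto M_\gamma$ on $\mathsf O_R^{\le m}$ is represented by an object $Q^m_\gamma$. It has finitely many nonzero layers, each a finite direct sum of modules $\tilde\Delta_\nu$. If $\operatorname{ht}\gamma\le m$, its top layer is $\tilde\Delta_\gamma$.*

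*Proof.* First drop condition 2. The functor is then represented by the module $\hat Q_\gamma$ induced from
$$D\otimes U(\hat{\mathfrak n})/U(\hat{\mathfrak n})_{\operatorname{ht}>m-\operatorname{ht}\gamma}.$$
Its layers are sums of the modules $\hat M_\nu\otimes_DV_\nu(\gamma)$, for $\operatorname{ht}\nu\le m$. Here
$$V_\nu(\gamma)=(\hat Q_\gamma/\hat{\mathfrak n}_-\hat Q_\gamma)_\nu$$
is a weight space of a right Verma module. The Chevalley anti-involution identifies it with $(\hat M_\nu)_\gamma$.

For $d>0$, the element $z_{i,-d}$ defines maps $\hat Q_{\gamma+d\delta}\to\hat Q_\gamma$. These make $\bigoplus_k\hat Q_{\gamma+k\delta}$ a filtered module over $\mathbb C[z_{i,-d}:d>0]$. By (F1), the induced action on $\bigoplus_kV_\nu(\gamma+k\delta)$ is the action of $\pm z_{i,d}$ on $\hat M_\nu$, which is free.

Taking the quotient by these generators therefore commutes with taking layers. The resulting quotient of $\hat Q_\gamma$ has layers that are finite sums of modules $\hat M_\nu$.

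On each $\hat M_\nu$, the elements $z_{i,0}-\sigma_i(\lambda+\tau)$ either form a regular sequence or generate the unit ideal. Their higher Koszul homology vanishes in both cases. So taking the quotient by them also commutes with taking layers, and this gives $Q^m_\gamma$. ∎

On the whole of $\mathsf O_R$, the group $\operatorname{Hom}(Q_\gamma^m,M)$ is cut out of $M_\gamma$ by finitely many equations. So the $Q^m_\gamma$ are finitely presented generators, and they lie in $\mathsf O_R^\Delta$.

**Lemma 5.2.** *Let $X\in\mathsf O_R^\Delta$. If every short exact sequence in $\mathsf O_R^\Delta$ ending in $X$ splits, then $X$ is projective in $\mathsf O_R$.*

*Proof.* Let $M\to X$ be onto. Lift to $M$ the highest weight vectors of the successive quotients of a standard filtration of $X$. For large $m$ this gives a map $Q=\bigoplus_iQ^m_{\gamma_i}\to M$ whose composite to $X$ is onto.

The kernel of $Q\to X$ is filtered by the kernels of the maps from the $Q^m_{\gamma_i}$ onto their standard quotients. These kernels lie in $\mathsf O_R^\Delta$ by Lemma 5.1. So $Q\to X$ splits, and hence so does $M\to X$. ∎

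Let $\mathfrak p$ be any prime of $S$, and write $\mathsf O_\Lambda=(\mathsf O_R)_\Lambda$. A nonzero object of $\mathsf O_\Lambda$ contains a nonzero weight vector killed by $\hat{\mathfrak n}$. It therefore has a simple subquotient $L(\mu_w)\langle k\rangle$, defined over $K$.

**Lemma 5.3.** *Let $L$ be such a simple object, and suppose it occurs in only finitely many of the modules $\bar M(\mu_y)\langle k\rangle$ over $K$. Then $L$ has a finitely presented projective cover $P$ in $\mathsf O_\Lambda$. The layers of $P$ are sums of modules $\hat M_\nu\otimes_DV_\nu$, with $V_\nu$ projective over $(D_\nu)_\Lambda$. For $\nu=y\lambda-\lambda-k\delta$, the rank of $V_\nu$ at the closed point $\xi=y\tau$ is $[\bar M(\mu_y)\langle k\rangle:L]$.*

*Proof.* The endomorphism ring of $(Q_\gamma^m)_\Lambda$ is finite over the complete local ring $\Lambda$. So $L$ has a projective cover $P^m$ in $\mathsf O_\Lambda^{\le m}$, which is a summand of some $(Q_\gamma^m)_\Lambda$. Its layers have the stated form, with $V_\nu=(P^m/\hat{\mathfrak n}_-P^m)_\nu$.

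The rank in question is the dimension of the space of maps from $P^m$ to the dual Verma module $M(\mu_y)^\vee\langle k\rangle$. Such a map lands in the common kernel of the $z_{i,d}$ with $d<0$. By (F1), this kernel is $\bar M(\mu_y)^\vee\langle k\rangle$. So the rank is the stated multiplicity whenever $\operatorname{ht}\nu\le m$.

By the finiteness assumption, $P^m$ is independent of $m$ for large $m$. Every finitely generated object lies in some $\mathsf O_\Lambda^{\le m}$, so this object is projective in $\mathsf O_\Lambda$. ∎

Take $\mathfrak p=\mathfrak m$, and let $P_0$ be the projective cover of $L(w_0\lambda)$. By (F4)(1), it has a filtration in which each $\Delta_w$ occurs once, without shift, and $\Delta_{w_0}$ is the top quotient.

**Lemma 5.4.** *We have $\operatorname{END}P_0=\tilde R$, and (M1) and (M2) hold.*

*Proof.* The $R$-module $\Psi\Delta_w$ is flat and nonnegatively graded, and its graded pieces are finite over $S$. By (F4)(1), its quotient by the graded maximal ideal is $\Psi\bar M(w\lambda)=\mathbb C$, in degree $0$. So $\Psi\Delta_w\cong R$, with $\xi$ acting as $w\tau$.

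Consequently $\operatorname{END}P_0=R\otimes_S\operatorname{End}P_0$, and the $D$-module $\operatorname{End}P_0$ is filtered by the graphs $\xi=w\tau$, each occurring once.

Let $P_{\rm fin}$ be the projective cover of the simple Verma $\mathfrak g$-module of highest weight $w_0\lambda-\rho$. Let $P^\circ$ be the $\hat{\mathfrak g}$-module induced from the $\mathfrak g[t]$-module $P_{\rm fin}\otimes_{Z(\mathfrak g)}S$. Consider the subcategory of $\mathsf O_R$ of objects in degrees $\ge0$ with $\xi=0$. On it, $P^\circ$ represents the exact functor
$$M\mapsto\operatorname{Hom}_{\mathfrak g}(P_{\rm fin},M_{\deg0}).$$
By (F5), $\operatorname{End}P^\circ=\operatorname{End}(P_{\rm fin})\otimes_{Z(\mathfrak g)}S$ is a quotient of $S$. So $P^\circ$ is the projective cover of $L(w_0\lambda)$ in this subcategory, that is, $P^\circ\cong P_0/\xi P_0$.

Thus $\operatorname{End}(P_0)/(\xi)$ is a quotient of $S$. By Nakayama's lemma, $D\to\operatorname{End}P_0$ is onto. Since $\operatorname{End}P_0$ is torsion-free over $S$, it is the image of $D$ in the product of the rings of the graphs. This image is $\mathbb C[\mathfrak t^*]\otimes_{\mathbb C[\mathfrak t^*]^W}S$. Hence $\operatorname{END}P_0=\tilde R$.

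Now (M1) follows from Lemma 5.1. For (M2), a nonzero subobject of $\Delta_w/\mathfrak q\Delta_w$ contains a nonzero singular vector, of some weight $\nu$. Since $U(\hat{\mathfrak n}_-)\otimes S/\mathfrak q$ is a domain, this vector generates a Verma module over $S/\mathfrak q$. The corresponding point of $D_\nu$ lies on one of the graphs. So this Verma module is a shift of some $\Delta_y/\mathfrak q\Delta_y$, which $\Psi$ does not kill. ∎

**Lemma 5.5.** *(M3) holds for $\mathsf O_R$.*

*Proof.* It suffices to find projectives of the required kind that map onto all simple objects.

Suppose that $\mu_w$ is antidominant over $K$. The generator of $\Psi M(\mu_w)$ is a nonzero degree $0$ map $(P_0)_\Lambda\to M(\mu_w)$. It is onto, because $P_0$ is generated in degree $0$ and the degree $0$ part of $M(\mu_w)$ is a simple $\mathfrak g$-module.

In the only remaining case, $\mathfrak p$ is resonant and $w\alpha>0$. Put $w'=ws_\alpha$. Two distinct graphs $y,y'$ meet over $\mathfrak p$ only if $y'=ys_\alpha$, and then $y\lambda\ne y'\lambda$. So every local factor of $(D_\nu)_\Lambda$ is $\Lambda$. By (F4)(2) and Lemma 5.3, the projective cover of $L(\mu_w)$ is a non-split extension
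$$0\to(\Delta_{w'})_\Lambda\langle-n\rangle\to P_w\to(\Delta_w)_\Lambda\to0. \tag{5.1}$$

After inverting $a$, the action of $\xi$ on $P_w$ is diagonalizable, with eigenvalues $w'\tau$ and $w\tau=w'\tau+a\,w\alpha$. Hence $\xi=w'\tau+Y\cdot w\alpha$ for an endomorphism $Y$ of $P_w$, which is $0$ on the submodule and $a$ on the quotient. So $\Psi P_w$ has the form (3.1), with some $f'$ of degree $n$ in place of $f$. We must show that $\bar f'\in K^\times\bar f$.

The endomorphism $Y$ factors through a map $(\Delta_w)_\Lambda\to P_w$. Modulo $a$, this map lands in the submodule and gives
$$\varphi:M(\mu_w)\to M(\mu_{w'})\langle-n\rangle,\qquad\Psi\varphi=\bar f'.$$
By (M2), $\Psi$ is faithful on maps into these Verma modules. If $\bar f'=0$, then $\varphi=0$ and $Y/a$ splits (5.1). So $\bar f'\ne0$.

The usual embedding of Verma $\mathfrak g$-modules induces an embedding $\iota:M(\mu_{w'})\to M(\mu_w)$ of degree $0$. Rescale it so that $\Psi\iota=1$. By faithfulness, $\iota\varphi$ is multiplication by $\bar f'$.

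Let $m$ and $m'$ be the highest weight vectors, and write $\varphi(m)=\vartheta m'$ with $\vartheta\in U(\hat{\mathfrak n}_-)_K$. The $\mathfrak t$-weight of $\vartheta$ is $n\,w\alpha$, which is positive. By the PBW theorem, $\vartheta\in t^{-1}\mathfrak n[t^{-1}]\,U(\hat{\mathfrak n}_-)_K$. Therefore
$$\bar f'm=\vartheta\,\iota(m')\in t^{-1}\mathfrak n[t^{-1}]\,M(\mu_w).$$

Apply the map to the Wakimoto module (F3) that sends $m$ to $|0\rangle\otimes1$. The left side becomes $|0\rangle\otimes\mathrm{Mi}_{\mu_w}(\bar f')$. The right side lands in $(M_{\mathfrak g})_{\deg>0}\otimes\Pi_{\mu_w}$. So $\mathrm{Mi}_{\mu_w}(\bar f')=0$, and Lemma 3.2(2) gives $\bar f'\in K^\times\bar f$. ∎

## 6. The Springer model

Let $H$ be the adjoint group of $\mathfrak h$, with flag variety $\mathcal B$. Let $\tilde{\mathfrak h}\to\mathfrak h$ be the Grothendieck–Springer map. Regard $\mathfrak b$ as the fibre of $\tilde{\mathfrak h}\to\mathcal B$ over the base point, and let $o$ be its origin.

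Let $W_{\rm aff}=W\ltimes\mathbb Z\check\Phi_\lambda$. Write $\mathsf T_y$ for the positive lift of $y\in W_{\rm aff}$ to the braid group. The Bernstein elements $\theta_\kappa$ satisfy $\theta_\kappa=\mathsf T_{t_\kappa}$ for dominant $\kappa$. We use the following results from [BR] and [BM, §§1–2].

**(B1)** The braid group acts on $D^b\mathrm{Coh}(\tilde{\mathfrak h})$ by $H$-equivariant kernels on $\tilde{\mathfrak h}\times_{\mathfrak h}\tilde{\mathfrak h}$, compatibly with base change over $\mathfrak h$. The element $\theta_\kappa$ acts by tensoring with $\mathcal O(\kappa)$, which is ample for strictly dominant $\kappa$.

For a simple reflection $s\in W$, the kernel of $\mathsf T_s$ is $\mathcal O_{Z_s}$, where $Z_s$ is the closure of the graph of $s$. Each projection $Z_s\to\tilde{\mathfrak h}$ is the blow-up of a smooth subvariety of codimension two. Its fibre over $o$ is the Schubert line $\Sigma_s\subset\mathcal B$.

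**(B2)** For every simple affine reflection $s$ there is a self-adjoint reflection functor $\Theta_s$. There are equivariant triangles of kernels
$$\mathrm{id}\to\Theta_s\to\mathsf T_s,\qquad \mathsf T_s^{-1}\to\Theta_s\to\mathrm{id}.$$

**(B3)** A finite direct sum $\mathcal E$ of objects $\Theta_{s_1}\cdots\Theta_{s_k}\mathcal O$, including $\mathcal O$ itself, is a vector bundle and a tilting generator. We have $A=A^{\mathfrak h}=\operatorname{End}(\mathcal E)^{\rm op}$. Under $R\operatorname{Hom}(\mathcal E,-)$, the functor $\Theta_s$ is tensoring with an $A$-bimodule that is finite projective on each side.

We write the action on the left. The opposite convention is converted to ours by conjugating by $\mathsf T_{w_0}$ and relabelling by $-w_0$. This replaces $\mathcal E$ by another vector bundle [BM, §1.8] and does not change $A$.

The cocharacter $\lambda$ of $H$ grades $A$. For a graded $\mathbb C[\mathfrak b]$-algebra $R'$, put $A_{R'}=A\otimes_{\mathbb C[\mathfrak h]}R'$. The functors above act on complexes of graded $A_{R'}$-modules. By (B2) and (B3), $\mathsf T_s$ is right exact and $\mathsf T_s^{-1}$ is left exact. Define
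$$P_0'=\operatorname{Hom}(\mathcal E,\mathcal O)\otimes_{\mathbb C[\mathfrak h]}R',\qquad \Delta_1'=\mathcal E^*|_{\mathfrak b}\otimes_{\mathbb C[\mathfrak b]}R',\qquad\Delta_w'=\mathsf T_w\Delta_1',$$
and put $\Psi'=\operatorname{HOM}(P'_0,-)$.

**Lemma 6.1.**

1. *The complex $\Delta'_w$ is a module, flat over $R'$. Moreover $\Psi'\Delta'_w\cong R'$, with $\xi=w\tau$.*
2. *If $\Delta$ is standard and $s$ is a simple affine reflection, then one of $\mathsf T_s^{\pm1}\Delta$ is standard.*
3. *Up to shift, every $\Delta_w'$ is reached from $\Delta'_{w_0}$ by a chain of standard objects, each obtained from the previous one by applying some $\mathsf T_s$.*

*Proof.* For strictly dominant $\kappa$ and $w\in W$ we have
$$\ell(wt_\kappa)=\ell(w)+\ell(t_\kappa),\qquad \ell(t_\kappa w^{-1})=\ell(t_\kappa)-\ell(w).$$
Also, $\theta_\kappa\Delta'_1$ is a shift of $\Delta'_1$.

(1) Let $F$ be a graded $R'$-module. Then
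$$\Delta_w'\otimes^L_{R'}F=\mathsf T_w(\Delta_1'\otimes F)=\mathsf T_{t_\kappa w^{-1}}^{-1}\theta_\kappa(\Delta_1'\otimes F).$$
The middle term lies in cohomological degrees $\le0$, and the last term lies in degrees $\ge0$. So $\Delta'_w$ is a flat module. By (B1), $\mathsf T_s\mathcal O\cong\mathcal O$ for $s\in W$ simple, and $\mathsf T_s$ twists the action of $\xi$ by $s$. This gives the formula for $\Psi'\Delta_w'$.

(2) If $y=wt_\kappa$ with $\kappa$ strictly dominant, then $\mathsf T_y\Delta_1'$ is a shift of $\Delta'_w$. If $\kappa$ is deep in the dominant chamber, then $sy$ has the same form, and $\mathsf T_{sy}=\mathsf T_s^{\pm1}\mathsf T_y$.

(3) Choose a reduced expression $t_\kappa w_0=s_k\cdots s_1$. For $\kappa'$ sufficiently deep, the elements $s_j\cdots s_1w_0t_{\kappa'}$ have the form used in (2), and their lengths increase with $j$. This gives a chain from a shift of $\Delta'_{w_0}$ to a shift of $\Delta_1'$. Continue along a reduced expression for $w$. ∎

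**Lemma 6.2.** *The bundle $\det\mathcal E$ has nonnegative degree on every complete curve in $\tilde{\mathfrak h}$, also after extension of scalars.*

*Proof.* Apply Lemma 6.1(1) with $R'=\mathbb C$, the residue field of $o$. It shows that $R\operatorname{Hom}(\mathcal E,\mathsf T_s\mathcal O_o)$ lies in degree $0$ for $s\in W$ simple.

The complex $\mathsf T_s\mathcal O_o$ is the derived fibre of the blow-up. Its lowest cohomology sheaf is $\mathcal O_{\Sigma_s}(-1)$, in degree $-1$. So $\operatorname{Hom}(\mathcal E,\mathcal O_{\Sigma_s}(-1))=0$, and hence $\deg\mathcal E|_{\Sigma_s}\ge0$.

Finally, $\det\mathcal E$ is pulled back from $\mathcal B$, and a line bundle on $\mathcal B$ with nonnegative degree on all Schubert lines is nef. ∎

From now on take $R'=R$, using Lemma 3.1. Let $\mathcal C$ be the category of graded $A_R$-modules.

**Lemma 6.3.** *The data $(\mathcal C,P_0',\Delta_w')$ form a model, and $P_0'$ is good.*

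*Proof.* We have $\operatorname{END}P_0'=\Gamma(\tilde{\mathfrak h},\mathcal O)\otimes_{\mathbb C[\mathfrak h]}R=\tilde R$. Condition (M1) holds with the shifts of $A_R$ as generators.

Let $\epsilon\in A$ be the idempotent of the summand $\mathcal O$. The map $\tilde{\mathfrak h}\to\mathfrak h$ is finite over the regular locus, so $A/A\epsilon A$ is supported on the complement of that locus. By Lemma 3.1(3), there is therefore an element of $R\setminus\mathfrak mR$ that annihilates every module killed by $\Psi'$. This element is nonzero in each domain $R/\mathfrak qR$. Hence every $R$-flat module is good, which proves (M2) and the claim about $P_0'$.

For non-resonant $\mathfrak p$, condition (M3) follows from the same support statement and Lemma 3.2(1).

Let $\mathfrak p$ be resonant. By equivariance we may replace $x$ by $\tau+fE_\alpha$. It then suffices to work over $\Lambda[\zeta]$ with the element $\tau+\zeta E_\alpha$, where $\deg\zeta=n$, and to substitute $\zeta=f$ at the end.

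This element lies in the Levi subalgebra with roots $\pm\check\alpha$, and it acts invertibly on the quotient of $\mathfrak h$ by that subalgebra. So $X=\tilde{\mathfrak h}\times_{\mathfrak h}\operatorname{Spec}\Lambda[\zeta]$ is a disjoint union of copies of the corresponding scheme for $\mathfrak{sl}_2$:
$$X=\coprod_{w\alpha>0}X_w,\qquad X_w=\{v(au+\zeta v)=0\}\subset\mathbb P^1_{\Lambda[\zeta]} .$$
The component $v=0$ is the constant Borel subalgebra $w^{-1}\mathfrak b$, and on it $\xi=w\tau$. On the other component $\xi=ws_\alpha\tau$. Thus $\Gamma(X_w,\mathcal O(1))$ is free on $u,v$, and $\xi$ acts on it by (3.1) with $f=\zeta$.

It remains to show that $\mathcal E|_{X_w}$ is a direct sum of shifts of $\mathcal O$ and $\mathcal O(1)$, with both occurring. We argue as in [VdB].

The scheme $X$ has the expected dimension, so the base change is Tor-independent, and $\mathcal E|_X$ is a tilting generator. Let $\Sigma=\mathbb P^1_K$ be the fibre of $X_w$ over $a=\zeta=0$. All fibres have dimension at most one, so $H^1$ is right exact. Hence $\operatorname{Ext}^1_\Sigma(\mathcal E|_\Sigma,\mathcal E|_\Sigma)=0$, and the degrees of the line bundle summands of $\mathcal E|_\Sigma$ differ by at most one.

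Degree $0$ occurs. Some other degree occurs too, since $R\operatorname{Hom}(\mathcal E,\mathcal O_\Sigma(-1))\ne0$. By Lemma 6.2, the degrees are $0$ and $1$.

Let $\mathcal F$ be a sum of shifts of $\mathcal O$ and $\mathcal O(1)$ on $X_w$, with a graded isomorphism $\mathcal F|_\Sigma\cong\mathcal E|_\Sigma$. Put $\mathcal G=\mathcal Hom(\mathcal F,\mathcal E)$. Right exactness and the graded Nakayama lemma give $H^1(X_w,\mathcal G)=0$. Then $H^1(X_w,(a,\zeta)\mathcal G)=0$ as well, since $(a,\zeta)\mathcal G$ is a quotient of $\mathcal G^{\oplus2}$.

So the isomorphism lifts to a graded map $\mathcal F\to\mathcal E|_{X_w}$. Its degeneracy locus has closed $\mathbb G_m$-stable image in $\operatorname{Spec}\Lambda[\zeta]$, and this image misses the point $a=\zeta=0$. The locus is therefore empty. ∎

## 7. The equivalence

**Theorem 7.1.** *For every dominant $\lambda$, there is a graded $R$-linear equivalence from $\mathsf O_R$ to the category of graded $A^{\mathfrak h}\otimes_{\mathbb C[\mathfrak h]}R$-modules. It sends $\Delta_w$ to $\Delta_w'$.*

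*Proof.* Proposition 4.1 gives an equivalence of exact categories $\mathsf F:\mathcal C^\Delta\to\mathsf O_R^\Delta$. Since $P_0'$ is good,
$$\mathsf F^{-1}P_0=\mathsf G'\tilde R=P_0' .$$
So $P_0'$ has a standard filtration with top quotient $\Delta'_{w_0}$.

By (B2) and Lemma 6.1(2), the exact functors $\Theta_s$ preserve $\mathcal C^\Delta$. By (B3), it follows that $A_R\in\mathcal C^\Delta$. Lemma 5.2 now shows that $P=\mathsf F(A_R)$ is projective in $\mathsf O_R$. It is finitely generated, and $\operatorname{END}(P)^{\rm op}=A_R$.

It remains to show that the shifts of $P$ generate. Call a standard object of $\mathcal C$ *covered* if it is the quotient of a projective object $P'\in\mathcal C^\Delta$ by a subobject in $\mathcal C^\Delta$. The object $\Delta'_{w_0}$ is covered. If $\Delta$ is covered by $P'$ and $\mathsf T_s\Delta$ is standard, then the composite
$$\Theta_sP'\to\Theta_s\Delta\to\mathsf T_s\Delta$$
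shows that $\mathsf T_s\Delta$ is covered. By Lemma 6.1(3), all standard objects are covered.

Each such $P'$ is a summand of a finite sum of shifts of $A_R$. Applying $\mathsf F$, we find that every $\Delta_w$ is a quotient of a sum of shifts of $P$. The same then holds for every simple object. Since every nonzero object has a simple subquotient, the shifts of $P$ generate $\mathsf O_R$. The equivalence is $\operatorname{HOM}(P,-)$. ∎

**Proof of Theorem A.** A nonzero $M\in\mathsf O_\chi$ has a nonzero vector killed by $\hat{\mathfrak n}$. The $z_{i,d}$ with $d<0$ kill this vector, so $\chi$ has a regular singularity. Choose $\mu$ with $\chi(z_{i,0})=\sigma_i(\mu)$.

By (F1), $\mathfrak t$ acts locally finitely on $M^{\hat{\mathfrak n}}$, with generalized weights in $W_{\mathfrak g}\mu-\rho$. Filter $M$ by the subspaces killed by $U(\hat{\mathfrak n})_{\operatorname{ht}>k}$. The subquotients embed in $\operatorname{Hom}(U(\hat{\mathfrak n})_{\operatorname{ht}=k},M^{\hat{\mathfrak n}})$, so $\mathfrak t$ acts locally finitely on $M$.

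Therefore $\mathsf O_\chi=\bigoplus_\lambda\mathsf O_{\chi,\lambda}$. Here $\lambda$ runs over the dominant elements of $W_{\mathfrak g}\mu$, and $\mathsf O_{\chi,\lambda}$ consists of the modules with generalized weights in $\lambda-\rho+\mathbb Z\Phi$. There are $[W_{\mathfrak g}:W]$ summands.

Fix $\lambda$, and regard $\chi$ as a homomorphism $R\to\mathbb C$. For $M\in\mathsf O_{\chi,\lambda}$, make $M[q^{\pm1}]$ an object of $\mathsf O_R$ as follows. An element $y\in\hat{\mathfrak g}$ of degree $d$ acts as $y\otimes q^d$. The point $\tau$ acts as $0$, and $\xi$ acts as the nilpotent part of the action of $\mathfrak t$.

The module $P_\chi=P\otimes_R\mathbb C_\chi$ lies in $\mathsf O_{\chi,\lambda}$, and evaluation at $q=1$ gives
$$\operatorname{Hom}_{\mathsf O_R}(P,M[q^{\pm1}])=\operatorname{Hom}_{\hat{\mathfrak g}}(P_\chi,M).$$
The left side is exact in $M$ and commutes with direct sums. It is nonzero for $M\neq0$, because $M[q^{\pm1}]$ is isomorphic to all its shifts. So $P_\chi$ is a compact projective generator.

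Moreover $P_\chi[q^{\pm1}]=P\otimes_R\mathbb C[q^{\pm1}]$, where $z_{i,d}\mapsto\chi(z_{i,d})q^d$. Hence
$$\operatorname{End}(P_\chi)^{\rm op}=\bigl(A_R\otimes_R\mathbb C[q^{\pm1}]\bigr)_{\deg0}=A^{\mathfrak h}_{x(\chi)} .$$
By Lemma 3.1(2), the pair $(\exp2\pi i\lambda,\,x(\chi))$ is conjugate to $(s,e)$. The Morita class of $A^{\mathfrak h}$ over $\mathbb C[\mathfrak h]$ is canonically attached to $\mathfrak h$ [BM]. So each summand $\mathsf O_{\chi,\lambda}$ is equivalent to $A_e^{\mathfrak h}\text{-Mod}$.

Finally, let $\mathfrak g=\mathfrak g_1\oplus\mathfrak g_2$, and let $P_1,P_2$ be compact projective generators for the two factors. Then
$$\operatorname{Hom}(P_1\otimes P_2,M)=\operatorname{Hom}_{\hat{\mathfrak g}_2}(P_2,\operatorname{Hom}_{\hat{\mathfrak g}_1}(P_1,M)).$$
So $P_1\otimes P_2$ is a compact projective generator, with endomorphism algebra $\operatorname{End}P_1\otimes\operatorname{End}P_2$. The algebra $A$ of a direct sum is also the tensor product, and the semisimple case follows. ∎

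## 8. Proof of Theorem B

Reduce Theorem 7.1 modulo the graded maximal ideal of $R$. Then $x$ becomes $e_0$, and $\bar M(w\lambda)$ corresponds to the finite-dimensional graded $A_{e_0}$-module $\Delta'_w\otimes_R\mathbb C$. This proves (a).

Let $\lambda$ be regular, so that $e_0=0$. Let $\mathbb T\subset H$ be the maximal torus, with character lattice $\mathbb X=\mathbb Z\check\Phi_\lambda$. For $C=w^{-1}C_0+\nu$, define a $\mathbb T$-equivariant $A_0$-module
$$Z_C=\mathsf T_w\theta_{-\nu}\mathcal O_o=\mathsf T_w\mathcal O_o\otimes\mathbb C_\nu .$$
The weight $\nu$ has degree $-\langle\lambda,\nu\rangle$. So, as a graded module, $Z_C$ corresponds to $\bar M(\operatorname{wt}C)$. The proof of Lemma 6.1 is $\mathbb T$-equivariant, and it gives $[\Theta_sZ_C]=[Z_C]+[Z_{Cs}]$.

Let $\mathcal K$ be the split Grothendieck group of finite-dimensional $\mathbb T$-equivariant projective $A_0$-modules. Let $\mathcal P$ be the free abelian group on the alcoves, with its right $W_{\rm aff}$-action and the action of $\mathbb X$ by translation. Define
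$$c:\mathcal K\to\mathcal P,\qquad c(P)=\sum_C\dim\operatorname{Hom}^{\mathbb T}(P,Z_C)\,C .$$
Then $c$ is $\mathbb Z[\mathbb X]$-linear, $c(\Theta_sP)=c(P)(1+s)$, and $c(P_0')=\sum_{w\in W}wC_0$.

We use the following consequence of modular localization ([BMR1], [BMR2], [BM, §§1.6, 5.1, 5.2]).

**(B4)** For $p\gg0$, the group $\mathcal K$ is identified with the split Grothendieck group of projective $G_1T$-modules in the principal block. The identification has these properties:

* it matches indecomposable objects;
* it matches $\Theta_s$ with wall crossing;
* it matches $P_0'$ with the projective whose baby Verma factors are the $\hat Z(wC_0)$, $w\in W$;
* it matches twisting by $\nu$ with twisting by $p\phi(\nu)$, where $\phi$ is an automorphism of the root system that depends on conventions.

Let $c':\mathcal K\to\mathcal P$ record baby Verma multiplicities. It is injective. By Humphreys reciprocity, it sends the indecomposable projectives to the elements $D_{C'}=\sum_Cd_{C,C'}C$.

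We compare $c$ and $c'$. The central element $\sum_{\kappa\in W\nu}t_\kappa$ acts on $\mathcal P$ as the sum of the translations by $W\nu$. Using $c'$, we see that it sends $[P_0']$ to $\sum_{\kappa\in W\nu}[P_0'\otimes\mathbb C_{\phi^{-1}\kappa}]$. Applying $c$ shows that $\phi$ preserves every $W$-orbit, so $\phi\in W$.

Thus $c$ and $\phi^{-1}c'$ are both linear over $\mathbb Z[\mathbb X]$ and $W_{\rm aff}$, and they agree on $[P_0']$. Over the fraction field of $\mathbb Z[\mathbb X]$, the $W_{\rm aff}$-module $\mathcal P$ is irreducible: the translations act on it by $|W|$ distinct characters, which $W$ permutes transitively. So $[P_0']$ generates $\mathcal K$ over that field, and $c=\phi^{-1}c'$.

The set of the $D_{C'}$ is stable under translations, and each $D_{C'}$ is invariant under the stabilizer of a special point ([Lu], [J, II.9]). The set is therefore $W$-stable. Hence for each $C'$ there is a simple $\mathbb T$-equivariant $A_0$-module $L$ with $[Z_C:L]=d_{C,C'}$ for all $C$.

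The module $L$ remains simple when the equivariance is forgotten, and its equivariant structures differ by characters of $\mathbb T$. As a graded module it therefore corresponds to some $L(\mu')$, and
$$[\bar M(\mu):L(\mu')]=\sum_{\operatorname{wt}C=\mu}d_{C,C'}. \tag{8.1}$$

It remains to identify $\mu'$. We have $d_{C',C'}=1$. By strong linkage [J, II.9], $d_{C,C'}\neq0$ only if $C$ is obtained from $C'$ by a sequence of upward reflections. Reflecting $w^{-1}C_0+\nu$ upward in the hyperplane $\langle\alpha,\cdot\rangle=m$, where $\alpha\in\Phi_\lambda^+$, adds
$$\langle\lambda,\check\alpha\rangle\bigl(-w\alpha+(m-\langle\alpha,\nu\rangle)\delta\bigr)$$
to its weight. This is a positive multiple of a positive affine root.

So the least $\mu$ for which the right side of (8.1) is nonzero is $\operatorname{wt}C'$. The least $\mu$ for which the left side is nonzero is $\mu'$. Hence $\mu'=\operatorname{wt}C'$, which proves (b). ∎

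## References

* [AF] T. Arakawa, P. Fiebig, *On the restricted Verma modules at the critical level*, Trans. Amer. Math. Soc. 364 (2012), 4683–4712.
* [AJS] H. H. Andersen, J. C. Jantzen, W. Soergel, *Representations of quantum groups at a p-th root of unity and of semisimple groups in characteristic p: independence of p*, Astérisque 220 (1994).
* [BL] R. Bezrukavnikov, Q. Lin, *Highest weight modules at the critical level and noncommutative Springer resolution*, arXiv:1108.1906.
* [BM] R. Bezrukavnikov, I. Mirković, *Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution*, Ann. of Math. 178 (2013).
* [BMR1] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).
* [BMR2] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Singular localization and intertwining functors for reductive Lie algebras in prime characteristic*, Nagoya Math. J. 184 (2006).
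* [BR] R. Bezrukavnikov, S. Riche, *Affine braid group actions on derived categories of Springer resolutions*, Ann. Sci. Éc. Norm. Supér. 45 (2012).
* [F] E. Frenkel, *Langlands Correspondence for Loop Groups*, Cambridge University Press, 2007.
* [FG1] E. Frenkel, D. Gaitsgory, *Local geometric Langlands correspondence and affine Kac–Moody algebras*, arXiv:math/0508382.
* [FG2] E. Frenkel, D. Gaitsgory, *D-modules on the affine flag variety and representations of affine Kac–Moody algebras*, arXiv:0712.0788.
* [FG3] E. Frenkel, D. Gaitsgory, *Localization of $\hat{\mathfrak g}$-modules on the affine Grassmannian*, Ann. of Math. 170 (2009).
* [FHL] I. Frenkel, Y.-Z. Huang, J. Lepowsky, *On axiomatic approaches to vertex operator algebras and modules*, Mem. Amer. Math. Soc. 104 (1993).
* [Fi] P. Fiebig, *On the subgeneric restricted blocks of affine category O at the critical level*, arXiv:1206.0683.
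* [J] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
* [Lo] I. Losev, *Quantum category O vs affine Hecke category*, arXiv:2310.03153.
* [Lu] G. Lusztig, *Hecke algebras and Jantzen's generic decomposition patterns*, Adv. Math. 37 (1980).
* [N] T. Nam, *Iwahori Fundamental Local Equivalence*, arXiv:2608.04207.
* [Ro] R. Rouquier, *q-Schur algebras and complex reflection groups*, Mosc. Math. J. 8 (2008).
* [RY] S. Raskin, D. Yang, *Affine Beilinson–Bernstein localization at the critical level*, Ann. of Math. 200 (2024), 487–527.
* [Si] Q. Situ, *Category O for hybrid quantum groups and non-commutative Springer resolutions*, arXiv:2308.07028.
* [So] W. Soergel, *Kategorie O, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).
* [VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
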